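\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hmargin=1in,vmargin=1.25in]{geometry}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\gen}{\mathsf g}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Closed $3$-Manifolds with Constant Ricci Eigenvalues $(\lambda,\lambda,\mu)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a double cover, which closed $3$-manifolds carry a metric with constant Ricci eigenvalues $(\lambda,\lambda,\mu)$ that is not locally homogeneous. They are the Seifert manifolds with non-zero Euler number. When $\pi_1$ is infinite, such a metric requires $\lambda<-\mu<0$. For all but countably many ratios $\lambda/\mu$ in this range, each of these manifolds carries families of such metrics of arbitrarily large dimension, all with the same curvature tensor. Hence Gromov's finiteness conjecture fails in dimension three, even for aspherical manifolds and analytic metrics.
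\end{abstract}

\maketitle

A Riemannian manifold is \emph{curvature homogeneous} when its curvature tensor is the same at all points, up to linear isometries of the tangent spaces. In dimension three this means that the Ricci eigenvalues are constant. The notion is due to Singer \cite{Si}.

\begin{question*}[Singer]
Does curvature homogeneity force local homogeneity?
\end{question*}

Sekigawa \cite{Se} found complete counterexamples, and the isoparametric hypersurfaces of \cite{FKM} give closed ones in high dimensions. Sekigawa's metrics depend on arbitrary functions. The following conjecture, see \cite{BKV,Br,SW2}, predicts that compactness removes such freedom.

\begin{conjecture*}[Gromov]
Let $M$ be a closed manifold and $R$ an algebraic curvature tensor. The isometry classes of curvature homogeneous metrics on $M$ modelled on $R$ form a finite dimensional space.
\end{conjecture*}

We consider both problems for $3$-manifolds with constant Ricci eigenvalues $(\lambda,\lambda,\mu)$, $\lambda\ne\mu$. The local theory is developed in \cite{Ko,Bu}. Brooks \cite{Br} studied the topology and geometry of the complete examples with $\mu=0$, and Schmidt and Wolfson \cite{SW2} constructed an infinite dimensional family of complete examples with $\mu<0$. None of these yields a closed manifold that is not locally homogeneous, since by \cite{SW1} there is no such manifold with $\mu\le0$. The case $\mu>0$ is quite different. We begin with the restrictions that remain.

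\begin{theorem}\label{thm:topology}
Suppose that $M^3$ is closed, has constant Ricci eigenvalues $(\lambda,\lambda,\mu)$, and is not locally homogeneous. Then $\lambda<0<\mu$. After passing to a double cover if the $\mu$-eigenline is not orientable, $M$ is orientable and has a fixed point free circle action with non-zero Euler number. If $\pi_1(M)$ is infinite, then $\lambda<-\mu$.
\end{theorem}

Our main result is a converse. For $\lambda<-\mu<0$ put $\kappa=2\lambda/(\lambda+\mu)$, so that $\kappa>2$.

\begin{theorem}\label{thm:main}
Let $M^3$ be closed and orientable, with a fixed point free circle action of non-zero Euler number. Let $\lambda<-\mu<0$, and assume that $\kappa+\sqrt{2\kappa}$ is irrational. Then for every $d$ there is a smooth $d$-parameter family of pairwise non-isometric real analytic metrics on $M$, all with Ricci eigenvalues $(\lambda,\lambda,\mu)$ and none locally homogeneous.

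If $M$ is a circle bundle of Euler number one over a closed oriented surface of positive genus, the irrationality assumption can be dropped.
\end{theorem}

The assumption excludes countably many ratios $\lambda/\mu$. For instance, the eigenvalues $(-2,-2,1)$ work on all of these manifolds at once. The two theorems give a sharp dichotomy.

\begin{corollary}\label{cor:gromov}
Let $R$ be a curvature tensor with Ricci eigenvalues $(\lambda,\lambda,\mu)$. If $\lambda<-\mu<0$, then Gromov's conjecture is false for $R$ on the Heisenberg nilmanifold. Otherwise, every closed curvature homogeneous $3$-manifold with curvature tensor $R$ and infinite fundamental group is locally homogeneous.
\end{corollary}

The metrics themselves have the following description. Scale so that $\mu=2$, and put
\[
P=-\tfrac14(\lambda+2),\qquad Q=P+1 .
\]
Let $\Sigma$ be a closed Riemann surface with cone points and $K$ its orbifold canonical bundle. Let $\cL$ be a holomorphic orbifold line bundle whose circle bundle is a manifold. Let $j\ge1$, and let $q$ be a non-zero holomorphic section of $K^2\otimes\cL^j$, with divisor $D$. Locally $q=F(z)\,\xi^j dz^2$, where $z$ is a uniformizing coordinate and $\xi=|\xi|e^{i\tau}$ is a fiber coordinate on $\cL^{-1}$. Write $d^2z=\frac i2dz\wedge d\bar z$ and $d^c=i(\bar\partial-\partial)$. A \emph{solution} for $(\Sigma,D)$ is a pair of $2$-forms on the orbifold which are locally $a=e^u d^2z$ and $b=|F|^2e^v d^2z$, where $u,v$ are smooth and
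\begin{equation}\label{star}
-\tfrac12\Delta u=Q|F|^2e^v-Pe^u,\qquad -\tfrac12\Delta v=Qe^u-P|F|^2e^v. \tag{$\star$}
\end{equation}

\begin{theorem}\label{thm:form}
Let $\lambda<0$ and $D\neq0$. For every solution, the metric
\begin{equation}\label{metric}
g=\Big(\tfrac14d^c(u+v)-\tfrac j2\,d\tau\Big)^2+\tfrac14\Big|e^{u/2}dz+\bar F e^{v/2-ij\tau}d\bar z\Big|^2
\end{equation}
on the circle bundle of $\cL^{-1}$ has Ricci eigenvalues $(\lambda,\lambda,2)$ and is not locally homogeneous. Conversely, every closed $3$-manifold with these two properties and orientable eigenline is of this form, unless it is a lens space.
\end{theorem}

Here $\mathbb S^3$ counts as a lens space. Theorem~\ref{thm:degree} below counts the solutions.

The idea of the proofs is as follows. For $\mu>0$ the unit eigenvector field $T$ of the eigenvalue $\mu$ need not be a Killing field of $g$. It is, however, a Killing field of a second metric built from $g$ and $\nabla T$, and this produces the Seifert fibration. The difference of the two metrics is governed by $q$, and the curvature conditions become \eqref{star}. When $\lambda<-\mu$ the degree of $D$ can be arbitrarily large, and the positions of its points are the moduli. The difficulty is to solve \eqref{star} in that range, where solutions may blow up. We find the blow-up masses and deform \eqref{star} to a single Liouville equation without crossing them. The degree formula of Chen and Lin \cite{CL} then applies.

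We claim no novelty for the local reduction to a system of Toda type. In lectures \cite{Bry}, Bryant related the equations for special eigenvalues to holomorphic curves in $\mathbb{CP}^2$, and \eqref{star} is the $SU(3)$ Toda system when $\lambda=3\mu$. Deformation to a scalar equation is the method of \cite{LZ,GZ}. Those papers assume that the coefficient matrix is non-negative, which ours is not.

Section~\ref{sec:prelim} derives the structure equations and Section~\ref{sec:metric} describes the metrics. Section~\ref{sec:compact} contains the a priori estimate and Section~\ref{sec:degree} the degree count. Theorem~\ref{thm:main} is proved in Section~\ref{sec:families}, and Theorems~\ref{thm:topology} and~\ref{thm:form} are completed in Section~\ref{sec:topology}.

\section{Preliminaries}\label{sec:prelim}

Let $M^3$ be closed and connected with constant Ricci eigenvalues $(\lambda,\lambda,\mu)$, $\lambda\neq\mu$. On a double cover if necessary, let $T$ be a unit eigenvector field for $\mu$, with dual form $\eta$. Planes containing $T$ have curvature $\mu/2$, and $T^\perp$ has curvature $\lambda-\mu/2$.

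\begin{lemma}\label{lem:nonpos}
If $\mu\le0$, then $M$ is locally homogeneous.
\end{lemma}

\begin{proof}
Every vector lies in a plane of curvature $\mu/2$, this value is an extremum of the sectional curvature, and no point is isotropic. For finite volume manifolds with these properties, \cite[Theorems 1.1 and 1.3]{SW1} state that $M$ is locally homogeneous if $\mu<0$, and that its universal cover is a product if $\mu=0$. In the second case the surface factor has constant curvature $\lambda$.
\end{proof}

From now on $\mu=2$. Since $\mathrm{Ric}=\lambda g+(2-\lambda)\eta\otimes\eta$, the contracted Bianchi identity gives $\nabla_TT=0$ and $\Div T=0$. The tensor $C(X)=-\nabla_XT$ on $T^\perp$ satisfies $\nabla_TC=C^2+I$. Taking the trace, we get
\begin{equation}\label{trdet}
\tr C=0,\qquad \det C=1 .
\end{equation}
In particular $C$ is nowhere symmetric, so $\eta$ is a contact form. Orient $T^\perp$ so that $d\eta$ is negative on it. For a local oriented orthonormal frame $e_1,e_2$ of $T^\perp$ with dual forms $\omega_1,\omega_2$, put
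\[
\omega=\omega_1+i\omega_2,\qquad \psi=\psi_1+i\psi_2=\langle\nabla T,e_1\rangle+i\langle\nabla T,e_2\rangle,\qquad \varphi=\langle\nabla e_1,e_2\rangle ,
\]
\[
\zeta_1=\omega+i\psi,\qquad \zeta_2=\bar\omega+i\bar\psi,\qquad a=\tfrac i2\zeta_1\wedge\bar\zeta_1,\qquad b=\tfrac i2\zeta_2\wedge\bar\zeta_2 .
\]

\begin{lemma}\label{lem:structure}
We have $\eta\wedge a\neq0$ and $\zeta_2=f\zeta_1$ with $|f|<1$, and
\begin{equation}\label{structure}
\begin{aligned}
d\zeta_1&=-i(\eta+\varphi)\wedge\zeta_1,&\qquad d(\eta+\varphi)&=Pa-Qb,\\
d\zeta_2&=-i(\eta-\varphi)\wedge\zeta_2,&\qquad d(\eta-\varphi)&=Pb-Qa .
\end{aligned}
\end{equation}
Conversely, if real forms $\eta,\varphi$ and complex forms $\zeta_1,\zeta_2$ on a $3$-manifold have these properties, then $\eta^2+\frac14|\zeta_1+\bar\zeta_2|^2$ has Ricci eigenvalues $(\lambda,\lambda,2)$, and $\eta$ is dual to the eigenvector field of the eigenvalue $2$.
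\end{lemma}

\begin{proof}
Cartan's structure equations read
\begin{equation}\label{cartan}
\begin{aligned}
d\omega&=-i\varphi\wedge\omega+\eta\wedge\psi,&\qquad d\eta&=\re(\psi\wedge\bar\omega),\\
d\psi&=-i\varphi\wedge\psi-\eta\wedge\omega,&\qquad d\varphi&=-\psi_1\wedge\psi_2-(\lambda-1)\,\omega_1\wedge\omega_2 .
\end{aligned}
\end{equation}
The left columns of \eqref{structure} and \eqref{cartan} are equivalent. Moreover,
\[
\zeta_1\wedge\zeta_2=-2i(\omega_1\wedge\omega_2-\psi_1\wedge\psi_2)-2\im(\psi\wedge\bar\omega),
\]
which vanishes by \eqref{trdet}. Whenever $\zeta_1\wedge\zeta_2=0$, substituting $\omega=\frac12(\zeta_1+\bar\zeta_2)$ and $\psi=\frac1{2i}(\zeta_1-\bar\zeta_2)$ gives
\[
\omega_1\wedge\omega_2=\psi_1\wedge\psi_2=\tfrac14(a-b),\qquad \psi\wedge\bar\omega=-\tfrac12(a+b).
\]
So the right columns are equivalent as well. Both $a-b$ and $a+b$ are positive on $T^\perp$. Hence $a$ is positive, $\zeta_2=f\zeta_1$, and $|f|<1$.

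For the converse, $|f|<1$ makes $\omega_1,\omega_2,\eta$ a coframe, and \eqref{cartan} holds. Its first row identifies $\varphi,\psi$ with the Levi-Civita connection forms, and its second row gives the curvature.
\end{proof}

Rotating the frame multiplies $\zeta_1$ and $\zeta_2$ by inverse unit complex numbers, and reversing $T$ conjugates them. So the symmetric tensors $|\zeta_1|^2$ and $|\zeta_2|^2$ are canonically determined by $g$, and $q=\zeta_1\zeta_2$ is globally defined. By \eqref{structure},
\begin{equation}\label{lie}
L_T|\zeta_1|^2=L_T|\zeta_2|^2=0,\qquad L_Tq=-2iq .
\end{equation}

Thus $|\zeta_1|^2$ is a metric on each local space of $T$-orbits. Choose a conformal coordinate $z$ there, and a frame with $\zeta_1=e^{u/2}dz$. Write $\zeta_2=Z\,dz$. On a transversal, \eqref{structure} says that $\partial Z/\partial\bar z$ is a smooth multiple of $Z$. Hence $Z$ is a holomorphic function $F$ times a smooth non-vanishing function, and $b=|F|^2e^vd^2z$ with $v$ smooth. Suppose that $b\not\equiv0$, so that the zeros of $F$ are isolated. By \eqref{structure}, the curvature forms of $|\zeta_1|^2$ and $|\zeta_2|^2$ are $Qb-Pa$ and $Qa-Pb$. This is \eqref{star}. Since $Q+P=-\lambda/2$, the function $W=\log(b/a)$ satisfies
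\begin{equation}\label{W}
\Delta W=\lambda e^u(1-e^W)\qquad\text{where }F\neq0 .
\end{equation}

\begin{lemma}\label{lem:rigid}
$M$ is locally homogeneous if and only if $b\equiv0$ or $\lambda\ge0$.
\end{lemma}

\begin{proof}
If $b\equiv0$, then $g=\eta^2+\frac14|\zeta_1|^2$, the metric $|\zeta_1|^2$ has constant curvature $-P$, and $d\eta=-a/2$. Such a metric is locally homogeneous.

Let $b\not\equiv0$ and $\lambda\ge0$. As $W<0$, the function $W$ is subharmonic, and it attains its maximum. So it is constant, and we can choose the frame so that $f$ is a positive constant. Then \eqref{structure} gives $\varphi\wedge\zeta_1=0$, hence $\varphi=0$. The coframe $\omega_1,\omega_2,\eta$ now has constant structure functions, so $M$ is locally homogeneous.

If $b\not\equiv0$ and $\lambda<0$, then \eqref{W} shows that the local isometry invariant $W$ is not constant.
\end{proof}

\section{Description of the Metric}\label{sec:metric}

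\begin{prop}\label{prop:construct}
Let $\lambda<0$ and $D\ne0$. For every solution $(a,b)$, formula \eqref{metric} defines a real analytic metric with Ricci eigenvalues $(\lambda,\lambda,2)$ that is not locally homogeneous. The orbits of $T$ are the fibers, and $a,b$ are the forms of Section~\ref{sec:prelim}.
\end{prop}

\begin{proof}
The function $u+v$ is unchanged by a change of the coordinate $z$. If $\xi$ is replaced by $e^H\xi$ with $H$ holomorphic, then $u+v$ increases by $2j\re H$ and $\tau$ increases by $\im H$. So the equation $|\xi|^{2j}=e^{u+v}$ defines a circle bundle $M\subset\cL^{-1}$. On $M$ put
\[
\zeta_1=e^{u/2}dz,\qquad \zeta_2=Fe^{v/2+ij\tau}dz,\qquad \eta+\varphi=\tfrac12d^cu,\qquad \eta-\varphi=\tfrac12d^cv-j\,d\tau .
\]
Since $d^c\re H=d\im H$, the form $\eta$ is globally defined. So are $|\zeta_1|^2$, $|\zeta_2|^2$ and $\zeta_1\zeta_2=q$, and therefore so is $g=\eta^2+\frac14|\zeta_1+\bar\zeta_2|^2$. The left column of \eqref{structure} follows by differentiation, and the right column is \eqref{star}.

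The function $W$ tends to $-\infty$ at $D$ and satisfies \eqref{W}. At its maximum this gives $W\le0$, and then the strong maximum principle gives $W<0$. Lemmas~\ref{lem:structure} and~\ref{lem:rigid} now apply. The metric is analytic because \eqref{star} is an analytic elliptic system.
\end{proof}

\begin{prop}\label{prop:converse}
If $M$ is not locally homogeneous and the flow of $T$ is periodic, then $g$ arises as in Proposition~\ref{prop:construct}.
\end{prop}

\begin{proof}
The orbit space $\Sigma$ is an orbifold, with the complex structure defined by $\zeta_1$. As $q\not\equiv0$, \eqref{lie} shows that the period is $\pi j$ for an integer $j\ge1$. Regard $M$ as the circle bundle of an orbifold line bundle $\cL^{-1}$, with $T=-\frac2j\partial_\tau$. The connection form $-\frac2j\eta$ gives $\cL^{-1}$ a holomorphic structure, in which $-\frac2j\eta=d\tau-d^c\log|\xi|$ on $M$.

Write $q=\Xi\,dz^2$. The left column of \eqref{structure} gives $d\Xi\wedge dz=-2i\,\Xi\,\eta\wedge dz$, and $\xi^j$ satisfies the same equation. Hence $\Xi=F(z)\xi^j$ with $F$ holomorphic, and $q$ is a holomorphic section of $K^2\otimes\cL^j$. With $u,v$ defined by this $F$, the identity $|q|^2=|\zeta_1|^2|\zeta_2|^2$ becomes $|\xi|^{2j}=e^{u+v}$. So $g$ is given by \eqref{metric}. Finally $D\neq0$, since otherwise $W$ has a minimum, contradicting \eqref{W}.
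\end{proof}

\section{Compactness}\label{sec:compact}

In Sections~\ref{sec:compact}--\ref{sec:families} we assume $\lambda<-2$. Then $P>0$ and
\[
\kappa=\frac{Q+P}{P}=\frac{Q^2}{P}-P .
\]
Let $\Sigma$ have genus $\gen$ and cone points $p_1,\dots,p_r$ of orders $m_1,\dots,m_r$. Put $c(p_i)=1/m_i$, and $c(p)=1$ at all other points. Write $D=\sum n(p)\,p$, where $n(p)$ is $c(p)$ times the order of $F$ in a uniformizing chart. Put
\[
k(p)=c(p)+n(p),\qquad N=\sum n(p),\qquad \chi=2-2\gen-\sum(1-c(p)).
\]
We call the cone points and the points of $D$ \emph{special}. If a solution has $\int a=2\pi A$ and $\int b=2\pi B$, then Gauss--Bonnet gives $QB-PA=\chi$ and $QA-PB=\chi+N$. Equivalently,
\begin{equation}\label{masses}
B=\chi+N/\kappa,\qquad A=(QB-\chi)/P .
\end{equation}
We take this as the definition of $A$ and $B$, and assume that $B>0$.

We will deform \eqref{star} with a parameter $\theta\in[0,1]$. First we define the mass that $b/2\pi$ can concentrate at a point. For $c,k>0$ and $y\ge0$ let
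\[
\Phi(y)=\kappa y^2-2ky-\frac\theta P\,\min_{s\le Qy}\big(s^2+2c(Qy-s)\big).
\]
The minimum is attained at $s=\min(Qy,c)$.

\begin{lemma}\label{lem:Y}
$\Phi$ has a unique positive zero $Y=Y(\theta,c,k)$. It is negative on $(0,Y)$ and positive on $(Y,\infty)$. Moreover:
\begin{enumerate}[(a)]
\item $\kappa Y-\frac{\theta Q}{P}\min(QY,c)>k$;
\item $Y$ is continuous, homogeneous of degree one in $(c,k)$, and strictly increasing and unbounded in $k$;
\item $Y(0,c,k)=2k/\kappa$, and $Y(1,c,k)$ is the larger root of $(Q+P)y^2-2(Pk+Qc)y+c^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\frac12\Phi'(y)=\kappa y-\frac{\theta Q}{P}\min(Qy,c)-k$ is convex, negative at $0$, and tends to $\infty$. So it changes sign exactly once. As $\Phi(0)=0$, this proves the first assertion and $\Phi'(Y)>0$, which is (a). Part (b) follows from the formula for $\Phi$. For (c), note that if $\theta=1$ and $0<Qy\le c$, then $\Phi(y)=-Py^2-2ky<0$.
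\end{proof}

Put $y_\theta=Y(\theta,1,1)$, so that $y_0=2/\kappa$ and $y_1=1+\sqrt{2/\kappa}$. Define
\begin{equation}\label{weights}
t=B/y_1,\qquad w(p)=Y(1,c(p),k(p))/y_1 .
\end{equation}
Then $w(p)\ge c(p)$, and $w(p)=1$ if $p$ is not special. We call $t$ \emph{critical} if $t=m+\sum_{p\in J}w(p)$ for an integer $m\ge0$ and a set $J$ of special points.

The deformation is chosen so that $t$ and $w$ stay fixed. By Lemma~\ref{lem:Y}(b) there is a unique $k_\theta(p)\ge c(p)$, continuous in $\theta$, with
\[
Y(\theta,c(p),k_\theta(p))=w(p)\,y_\theta .
\]
We have $k_1=k$ and $k_0=w$. Put $B_\theta=t\,y_\theta$ and $A_\theta=(QB_\theta-\chi)/P$.

Let $\nu$ be the area form of a smooth conformal metric of constant curvature and area one on the underlying surface. Let $\Lambda=-\frac1{4\pi}dd^c$. For a measure $\rho$, let $G\rho$ be the function of mean zero with $\Lambda G\rho=\rho-\rho(\Sigma)\nu$. The kernel $G(z,z')$ is symmetric and bounded below, and locally it is $-2\log|z-z'|$ plus a smooth function. Define
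\[
h=\exp\sum_p(1-c(p))\,G(\cdot,p),\qquad h_\theta=\exp\sum_p(1-k_\theta(p))\,G(\cdot,p).
\]
Near $p$ these behave like $|z|^{2c-2}$ and $|z|^{2k_\theta-2}$. Also $h_\theta\le Ch$, and $h\in L^{1+\epsilon}$ for small $\epsilon>0$. For continuous functions $U,V$ of mean zero put
\[
\alpha=A_\theta\frac{he^U\nu}{\int he^U\nu},\qquad \beta=B_\theta\frac{h_\theta e^V\nu}{\int h_\theta e^V\nu},\qquad \sigma=Q\beta-P\alpha ,
\]
and consider the system
\begin{equation}\label{S}
U=G\sigma,\qquad V=G\Big(\kappa\beta-\frac{\theta Q}{P}\sigma\Big). \tag{$S_\theta$}
\end{equation}
For $\theta=1$ the second equation is $V=G(Q\alpha-P\beta)$. By \eqref{masses}, the system then says that $a=2\pi\alpha$ and $b=2\pi\beta$ satisfy \eqref{star} away from the special points. At those points $u$ and $v$ are bounded in a uniformizing chart, hence smooth. So solutions of $(S_1)$ are exactly the solutions for $(\Sigma,D)$.

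\begin{prop}\label{prop:compact}
Suppose that $t$ is not critical and that one of the following holds.
\begin{enumerate}[(i)]
\item $\chi\le0$.
\item Each $w(p)$ is either at most $w_0$ or greater than $t$, and $t\ge t_0$. Here $w_0\geq1$ is arbitrary, and $t_0$ is a constant depending only on $\lambda$, the orders $m_i$ and $w_0$.
\end{enumerate}
Then $A_\theta>0$, and the solutions of \eqref{S}, $0\le\theta\le1$, are uniformly bounded.
\end{prop}

\begin{proof}
Positivity of $A_\theta$ is clear, since $\chi\le2$. We will use the following form of the Brezis--Merle inequality \cite{BM}. Let $\rho\geq0$ range over measures of bounded mass, having mass at most $m<c(p)$ in a fixed small disc about $p$. Then
\begin{equation}\label{BM}
he^{G\rho}\ \text{ is bounded in }L^{1+\epsilon}\text{ on any smaller disc, for some }\epsilon>0 .
\end{equation}
Indeed, Jensen's inequality reduces this to a bound for $|z|^{2c-2}|z-z'|^{-2m}$ in $L^{1+\epsilon}$, uniform in $z'$. That bound holds because $m<c\le1$.

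Let $(\theta_n,U_n,V_n)$ be a sequence of solutions. Passing to a subsequence, we may assume that $\theta_n\to\theta$, that $\alpha_n\to\alpha$ and $\beta_n\to\beta$ weakly, and that $U_n\to U$ and $V_n\to V$ in $L^1$. By Jensen's inequality, the denominators in $\alpha_n$ and $\beta_n$ are at least $1$. We may assume that they converge in $[1,\infty]$.

\smallskip
\emph{Step 1: the concentration set.} Since
\[
\kappa\beta_n-\tfrac{\theta_nQ}{P}\sigma_n=\theta_nQ\alpha_n+(1-\theta_n)\tfrac{Q^2}{P}\beta_n-P\beta_n
\]
and $G$ is bounded below, both $U_n$ and $V_n$ are at most $C\,G(\alpha_n+\beta_n)+C'$. By \eqref{BM} there is $\epsilon_0>0$ with the following property. If $(\alpha+\beta)(\{p\})<\epsilon_0$, then the densities of $\alpha_n,\beta_n$ are bounded in $L^{1+\epsilon}$ near $p$. In that case $p$ is not an atom, and $U_n,V_n$ converge uniformly near $p$.

Hence the set $S$ of atoms of $\alpha+\beta$ is finite, and it suffices to show that it is empty. Suppose that it is not. We have
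\[
\alpha=\alpha^r+\sum_{p\in S}x_p\delta_p,\qquad \beta=\beta^r+\sum_{p\in S}y_p\delta_p ,
\]
where $\alpha^r=C_1he^U\nu$ and $\beta^r=C_2h_\theta e^V\nu$ with constants $C_1,C_2\ge0$. Put $s_p=Qy_p-Px_p$. In the next two steps we fix $p\in S$, drop it from the notation, and write $k=k_\theta(p)$.

\smallskip
\emph{Step 2: we claim that}
\begin{equation}\label{absorb}
\min(Qy,c)\le s\le Qy .
\end{equation}
This is an absorption estimate of the kind found in \cite{Va}. The upper bound is just $x\ge0$. For the lower bound, fix $0<m<c$ and a small closed disc $\mathbb D$ about $p$. Let $\rho_n$ be the multiple of $Q\beta_n|_{\mathbb D}$ of mass $\min(Q\beta_n(\mathbb D),m)$. By Step 1, $U_n-G\rho_n$ is less than some constant $M_0$ on $\partial\mathbb D$. Let
\[
\Omega_n=\{U_n-G\rho_n>M_0\}\cap\mathbb D .
\]
Testing against increasing Lipschitz functions of $U_n-G\rho_n$ which approximate the indicator of $\Omega_n$, we get $\int_{\Omega_n}\Lambda(U_n-G\rho_n)\ge0$. Therefore
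\[
P\alpha_n(\Omega_n)\le\big(Q\beta_n(\mathbb D)-m\big)_++C\nu(\mathbb D).
\]
On $\mathbb D\setminus\Omega_n$ we have $\alpha_n\le A_{\theta_n}e^{M_0}he^{G\rho_n}\nu$. By \eqref{BM}, this part contributes nothing to the atom $x$. Letting $n\to\infty$, then shrinking $\mathbb D$, and then letting $m\to c$, we obtain $Px\le(Qy-c)_+$. This proves \eqref{absorb}. It also shows that $y>0$, since otherwise $x=y=0$.

\smallskip
\emph{Step 3: the Pohozaev identity}
\begin{equation}\label{poh}
\kappa y^2-2ky-\frac\theta P\big(s^2+2c(Qy-s)\big)=0 .
\end{equation}
We use the symmetrization method, as in \cite{OS}. Let $z$ be a coordinate on the underlying surface centered at $p$. Let $X$ be the position vector field $z$, multiplied by a cutoff which equals $1$ near $0$ and is supported in $|z|<\delta$. We can arrange that the Lipschitz constant of $X$ is independent of $\delta$. Below, $o(1)$ denotes terms which vanish when we let $n\to\infty$ and then $\delta\to0$.

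The function $\Div_\nu X+X\log h$ is bounded independently of $\delta$, is supported in $|z|<\delta$, and tends to $2c$ at $p$. Integrating the Lie derivative of $\alpha_n$ along $X$, and likewise that of $\beta_n$, gives
\[
\int (XU_n)\,\alpha_n=-2cx+o(1),\qquad \int(XV_n)\,\beta_n=-2ky+o(1).
\]
Since $V_n=\kappa G\beta_n-\frac{\theta_nQ}{P}U_n$, we also have
\[
\int(XV_n)\,\beta_n+\theta_n\int(XU_n)\,\alpha_n=\kappa\int (XG\beta_n)\,\beta_n-\frac{\theta_n}{P}\int(XG\sigma_n)\,\sigma_n .
\]
By symmetry of $G$,
\[
\int(XG\sigma_n)\,\sigma_n=\tfrac12\iint\mathcal K\;\sigma_n\otimes\sigma_n,\qquad \mathcal K=X_zG(z,z')+X_{z'}G(z,z').
\]
The kernel $\mathcal K$ is bounded independently of $\delta$, and it tends to $-2$ at $(p,p)$. If $z'$ lies outside the $\delta$-disc, then $\mathcal K$ vanishes for $z$ outside the disc, and it tends to $0$ uniformly as $z\to p$. The punctured $\delta$-disc has $(\alpha+\beta)$-measure $o(1)$. It follows that the last integral is $-s^2+o(1)$. In the same way, $\int(XG\beta_n)\beta_n=-y^2+o(1)$. Hence $2ky+2\theta cx=\kappa y^2-\theta s^2/P$, which is \eqref{poh}.

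\smallskip
\emph{Step 4: the case $\alpha^r\neq0$.} The mean of $U$ over the circle $|z|=\varrho$ about $p\in S$ is $(-2s_p+o(1))\log\varrho$ as $\varrho\to0$. Since $he^U$ is integrable, Jensen's inequality gives $s_p\le c(p)$. By \eqref{absorb}, $s_p=\min(Qy_p,c(p))$. So \eqref{poh} says that $\Phi(y_p)=0$, and thus $y_p=w(p)y_\theta$ for all $p\in S$.

By Lemma~\ref{lem:Y}(a), the measure $\Lambda V$ has an atom of mass greater than $k_\theta(p)$ at $p$. The same argument with circular means shows that $h_\theta e^V$ is not integrable, so $\beta^r=0$. Therefore
\[
t\,y_\theta=B_\theta=\sum_{p\in S}w(p)\,y_\theta ,
\]
and $t$ is critical. This is a contradiction.

\smallskip
\emph{Step 5: the case $\alpha^r=0$.} Now
\[
\chi=\sigma(\Sigma)=Q\beta^r(\Sigma)+\sum_{p\in S}s_p .
\]
Each $s_p$ is positive by \eqref{absorb}. Hence $\chi>0$, and we are in case (ii). By \eqref{poh} we have $\Phi(y_p)\ge0$, so that
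\[
w(p)\,y_\theta\le y_p\le B_\theta=t\,y_\theta .
\]
In particular $w(p)\le w_0$ for $p\in S$, which bounds $k_\theta(p)$. Also $y_p\ge c(p)y_\theta$, so \eqref{absorb} bounds $s_p$ from below. As $\chi\le2$, this bounds the number of points of $S$. Finally, $s_p\le2$ and \eqref{poh} bound each $y_p$, while $\beta^r(\Sigma)\le2/Q$. Thus $t\,y_\theta$ is bounded in terms of $\lambda$, the $m_i$ and $w_0$. This is a contradiction if $t_0$ is large.
\end{proof}

\section{Counting Solutions}\label{sec:degree}

We use the following result of Chen and Lin \cite{CL}; see also \cite[Section 5]{Er}. We state it in our notation.

\begin{theorem*}[Chen--Lin]
Let $w(p)>0$ be given at $l$ special points, and let $h_0=\exp\sum(1-w(p))G(\cdot,p)$. If $t>0$ is not critical, then the solutions of mean zero of
\begin{equation}\label{scalar}
\Delta_\nu V+8\pi t\Big(\frac{h_0e^V}{\int h_0e^V\nu}-1\Big)=0
\end{equation}
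are uniformly bounded. Their Leray--Schauder degree is the sum of the coefficients of the terms with exponent less than $t$ in
\begin{equation}\label{gen}
\mathcal G(x)=(1-x)^{2-2\gen-l}\prod_{p\ \mathrm{special}}\big(1-x^{w(p)}\big).
\end{equation}
\end{theorem*}

Let $E$ be the Banach space of pairs of continuous functions of mean zero. The right hand sides of \eqref{S} define a map $\mathcal F_\theta:E\to E$. The weight $h_\theta$ depends continuously on $\theta$ in $L^{1+\epsilon}$, and $G:L^{1+\epsilon}\to C^0$ is compact. So $\mathcal F_\theta$ is a compact homotopy.

\begin{theorem}\label{thm:degree}
Under the assumptions of Proposition~\ref{prop:compact}, the solutions for $(\Sigma,D)$ form a compact set. The degree of $I-\mathcal F_1$ on a large ball is the sum of the coefficients of the terms of \eqref{gen} with exponent less than $t$, where $t$ and $w$ are given by \eqref{weights}.
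\end{theorem}

\begin{proof}
By Proposition~\ref{prop:compact}, the degree equals that of $I-\mathcal F_0$. The second equation of $(S_0)$ is $V=\kappa G\beta$, which does not involve $U$. Since $k_0=w$ and $4\pi\kappa B_0=8\pi t$, it is exactly \eqref{scalar}.

Now multiply the first component of $\mathcal F_0$ by a parameter in $[0,1]$. For the fixed points of this homotopy, $V$ solves \eqref{scalar} and so is bounded. Then $G\beta$ is bounded, and hence $U$ is bounded above. Therefore the density of $\alpha$ is bounded in $L^{1+\epsilon}$, and $U$ is bounded. When the parameter is $0$, the degree is that of \eqref{scalar}.
\end{proof}

\section{Families of Metrics}\label{sec:families}

We now prove Theorem~\ref{thm:main}. We first find divisors of large degree for which Theorem~\ref{thm:degree} gives a non-zero count, and then we move them.

Make the circle action on $M$ effective, and let $\Sigma$ be its orbit space. If $\gen=0$, we may assume that $r\ge2$. Indeed, otherwise $M$ is a lens space $\mathbb S^3/\Gamma$ with $\Gamma\subset U(1)\times U(1)$, and we can use instead the circle action with weights $(2,3)$. Write $M$ as the circle bundle of $\cL^{-1}$, and orient $\Sigma$ so that $\deg\cL>0$. Fix a complex structure on $\Sigma$.

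Choose a point $x_0$ that is not a cone point. The conformal and anticonformal maps of $\Sigma$ which fix $x_0$ and preserve the set of cone points form a finite group. Choose a second point $x_1\neq x_0$, not a cone point, that is fixed by no non-trivial element of this group.

Let $j$ be a large multiple of $2m_1\cdots m_r$. Then $\cL^j$ is an ordinary line bundle of even degree. Define the integer $n$ by
\[
2n=4\gen-4+j\deg\cL .
\]
As $j$ varies, $n$ runs through an arithmetic progression. Let $K_0$ be the canonical bundle of the underlying surface. Since $\mathrm{Pic}^0(\Sigma)$ is divisible, $\cL$ has a holomorphic structure with $K_0^2\otimes\cL^j\cong\mathcal O(nx_0+nx_1)$. Then $K^2\otimes\cL^j$ has a holomorphic section $q_0$ with divisor
\[
D_0=nx_0+nx_1+2\sum_i(1-1/m_i)\,p_i .
\]

\begin{lemma}\label{lem:nonzero}
Under the assumptions of Theorem~\ref{thm:main}, there are arbitrarily large $n$ for which Theorem~\ref{thm:degree} applies to $D_0$ and gives a non-zero degree.
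\end{lemma}

\begin{proof}
By \eqref{masses},
\[
B=\frac{2n}\kappa+2-\delta,\qquad \delta=2\gen+\Big(1-\frac2\kappa\Big)\sum_i\Big(1-\frac1{m_i}\Big)>0 .
\]
By Lemma~\ref{lem:Y}(c), the number $w(x_0)y_1=w(x_1)y_1$ is the larger root of
\[
y^2-2\Big(1+\frac n\kappa\Big)y+\frac1{Q+P},
\]
so it equals $2n/\kappa+2-O(1/n)$. Hence $w(x_0)=w(x_1)>t$ for large $n$. The numbers $w_i=w(p_i)$ do not depend on $n$, so condition (ii) of Proposition~\ref{prop:compact} holds for large $n$.

For $J\subset\{1,\dots,r\}$ put $w_J=\sum_{i\in J}w_i$. If $t$ is not congruent to any $w_J$ modulo $1$, then it is not critical. The factors of \eqref{gen} belonging to $x_0$ and $x_1$ do not affect exponents less than $t$. So the degree is the sum $\mathfrak d(t)$ of the coefficients with exponent less than $t$ in
\[
\mathcal G_0(x)=(1-x)^{-2\gen-r}\prod_i(1-x^{w_i}).
\]
For large $t$,
\[
\mathfrak d(t)=\sum_J(-1)^{|J|}\binom{\lfloor t-w_J\rfloor+2\gen+r}{2\gen+r}.
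\]
The points $w_J$, which include $w_\emptyset=0$, cut $\R/\Z$ into arcs. Over each arc, $\mathfrak d(t)$ is a polynomial in $\lfloor t\rfloor$. If all of these polynomials vanished, then $\mathcal G_0$ would be a finite sum whose coefficients add up to zero. This is impossible, because $\mathcal G_0(x)\sim(1-x)^{-2\gen}\prod w_i$ as $x\to1$. So there is an open arc over which $\mathfrak d(t)\ne0$ for all large $t$.

Finally,
\[
t=\frac{2n}{\kappa+\sqrt{2\kappa}}+\frac{2-\delta}{y_1}.
\]
If $\kappa+\sqrt{2\kappa}$ is irrational, then $t$ lies over that arc for infinitely many $n$ in our progression.

If instead $r=0$ and $\deg\cL=1$, then $n$ takes all large integer values. Consecutive values of $t$ differ by less than $\frac12$, so $t\notin\Z$ for infinitely many $n$. For these, $\mathfrak d(t)=\binom{\lfloor t\rfloor+2\gen}{2\gen}>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
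Fix a large $n$ as in Lemma~\ref{lem:nonzero}. Consider the meromorphic functions on $\Sigma$ with poles bounded by $(n-2)x_0+(n-3)x_1$. By Riemann--Roch they form a space of dimension $2n-4-\gen$. Let $\mathcal A$ be an affine hyperplane in this space which contains $1$ but not $0$. For $f\in\mathcal A$, the section $fq_0$ is holomorphic, with divisor $D_f=D_0+\Div f$. Distinct $f$ have distinct divisors.

The system $(S_1)$ for $D_f$ is obtained from the one for $D_0$ by replacing $h_1$ with $|f|^2h_1$. This weight is a quadratic polynomial in $f$ with values in $L^{1+\epsilon}$. So we obtain a real analytic family of compact maps $\mathcal F^f:E\to E$. For $f$ near $1$, the degree of $I-\mathcal F^f$ on a fixed large ball is the same as for $f=1$, and so is non-zero. Hence the set
\[
\mathcal Z=\{(f,U,V):\mathcal F^f(U,V)=(U,V)\}
\]
projects onto a neighborhood of $1$ in $\mathcal A$.

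The equation defining $\mathcal Z$ is analytic and Fredholm. By Lyapunov--Schmidt reduction, $\mathcal Z$ is locally an analytic subset of a finite dimensional analytic submanifold. It is therefore a countable union of finite dimensional analytic submanifolds. By Sard's theorem, the projection to $\mathcal A$ is a submersion at some point of one of them. Thus over some non-empty open set $\mathcal O\subset\mathcal A$ there are solutions which depend smoothly on $f$.

By Proposition~\ref{prop:construct}, these give metrics $g_f$ on $M$ with Ricci eigenvalues $(\lambda,\lambda,2)$, none of them locally homogeneous. By elliptic regularity they form a smooth family.

Our linear system has no base points when $n$ is large. So by Bertini's theorem we may shrink $\mathcal O$ so that each $D_f$ has multiplicity $2$ at $x_0$, multiplicity $3$ at $x_1$, and multiplicity at most $1$ at every other point that is not a cone point. Suppose that $g_f$ and $g_{f'}$ are isometric. An isometry preserves the orbits of $T$ and the tensors $|\zeta_1|^2$ and $|\zeta_2|^2$. It therefore induces a conformal or anticonformal map of $\Sigma$ which preserves the set of cone points and takes $D_f$ to $D_{f'}$. This map fixes $x_0$ and $x_1$, so it is the identity, and $f=f'$.

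The family has real dimension $2(2n-5-\gen)$, and $n$ can be taken arbitrarily large.
\end{proof}

\section{Topology}\label{sec:topology}

\begin{proof}[Proof of Theorems~\ref{thm:topology} and~\ref{thm:form}]
Suppose that $M$ is not locally homogeneous. By Lemmas~\ref{lem:nonpos} and~\ref{lem:rigid}, we have $\lambda<0<\mu$ and $b\not\equiv0$. As before, let $\mu=2$. The contact form $\eta$ orients $M$.

By \eqref{lie}, the flow of $T$ preserves the metric $\eta^2+|\zeta_1|^2$. Its closure in the isometry group of this metric is a torus $\mathbb T$, which preserves $\eta$. Choose a circle subgroup of $\mathbb T$ with a generator $X$ so close to $T$ that $\eta(X)>0$. This circle acts without fixed points, and $\eta/\eta(X)$ is a connection form for it. The curvature of this connection vanishes nowhere, because $\ker\eta$ is a contact structure. So the Euler number is non-zero. By \cite[Theorem 5.3]{Sc}, $M$ then has the geometry of $\mathbb S^3$, $\mathrm{Nil}$ or $\widetilde{SL}_2$, according as the orbifold Euler characteristic of the orbit space is positive, zero or negative.

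Suppose that $\dim\mathbb T\ge2$. A closed orientable $3$-manifold with an effective action of a $2$-torus is $T^3$, $\mathbb S^2\times\mathbb S^1$ or a lens space \cite{Ne}. The first two have none of the three geometries above. So $M$ is a lens space, and $\pi_1(M)$ is finite.

If $\dim\mathbb T=1$, then the flow of $T$ is periodic and Proposition~\ref{prop:converse} applies. Together with Proposition~\ref{prop:construct}, this proves Theorem~\ref{thm:form}. If in addition $-2\le\lambda<0$, then $P\le0<Q$, and so
\[
2\pi\chi=\int_\Sigma(Qb-Pa)>0 .
\]
Hence $M$ is spherical and $\pi_1(M)$ is finite. This proves Theorem~\ref{thm:topology}.
\end{proof}

Corollary~\ref{cor:gromov} follows, since the Heisenberg nilmanifold is the circle bundle of Euler number one over the torus.

\begin{remark}
The moduli space in Theorem~\ref{thm:main} is infinite dimensional because it contains cells of every dimension. We do not obtain metrics depending on an arbitrary function. In fact, \eqref{metric} has volume
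\[
\tfrac12\pi^2j(A-B)=\pi^2jN/|\lambda| ,
\]
so the volume grows with the dimension of our families. Our arguments leave three cases undecided: the countably many excluded ratios $\lambda/\mu$ on a general Seifert manifold, the range $-\mu\le\lambda<0$ when $\pi_1$ is finite, and three distinct Ricci eigenvalues.
\end{remark}

\end{document}
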